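\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,cite,hyperref}
\usepackage[letterpaper, margin=1in]{geometry}

\title{The Efimov Effect for Five Particles on a Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\Real}{\mathbf R}
\newcommand{\brac}[1]{\left< #1 \right>}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\renewcommand{\phi}{\varphi}
\newcommand{\mc}{\mathcal}
\newcommand{\grad}{\nabla}
\newcommand{\one}{\mathbf 1}
\newcommand{\loc}{\mathrm{loc}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\begin{document}
\maketitle

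\begin{abstract}
We prove the prediction of Nishida and Son \cite{NS} that five bosons on a line, at a four-body resonance, have infinitely many bound states, with binding energies satisfying $E_n/E_{n+1}\to e^{2\pi/\sigma_0}\approx 154$. Three-body forces and resonant pair forces are allowed and do not change the constant. We also find the asymptotics of the eigenvalue counting function for arbitrary masses, and we show that the effect can be produced by a smooth, compactly supported pair potential alone.
\end{abstract}

\section{Introduction}

This paper concerns the Schr\"odinger operator of five particles that move on a line and interact through short-range forces. We assume that no proper subsystem has negative spectrum, and ask whether the whole system can nevertheless have infinitely many negative eigenvalues. Our main result, Theorem \ref{main}, shows that for identical particles with absent or resonant pair forces this happens exactly at a four-body resonance, and that the eigenvalues then follow a universal geometric law. For unequal masses see Theorem \ref{count}, and for an example with pair forces only see Theorem \ref{paironly}.

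\subsection{Notation}

All functions are real valued. The Laplacian has the sign that makes $\Delta\geq 0$, and for a positive weight $w$ we put $\Delta_w=-w^{-1}\mathrm{div}(w\grad\,\cdot)$. For a point $x$ of a Euclidean space we write $\brac{x}=2+\abs{x}$, $r=\abs{x}$ and $s=\log r$. If $B$ is a ball, $2B$ is the concentric ball of twice the radius. The relation $a\preceq b$ means that $a\leq cb$ for a constant $c>0$, and $a\asymp b$ means that $a\preceq b\preceq a$.

If $Q$ is the quadratic form of a Schr\"odinger operator and $\sum_j\xi_j^2=1$ near the support of $u$, we have the localization formula
\begin{equation}\label{ims}
Q(u)=\sum_jQ(\xi_ju)-\int \sum_j\abs{\grad \xi_j}^2u^2 .
\end{equation}

\subsection{Background and Overview}

Efimov \cite{Ef} found that three particles in $\Real^3$ with resonant short-range pair forces have infinitely many bound states. This was proved by Yafaev \cite{Ya}. Variational proofs are due to Ovchinnikov and Sigal \cite{OS} and Tamura \cite{Ta}, and Sobolev \cite{So} obtained the logarithmic asymptotics of the counting function. Results excluding the effect were proved by Gridnev \cite{Gr} for four bosons in $\Real^3$, and by Hundertmark, Schulz and Vugalter \cite{HSV} for three bosons on separate lines. For particles on a single line the closest earlier result is also negative. We state it for bounded potentials.

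\begin{theorem}\label{bbv} (Barth, Bitter, Vugalter \cite{BBV}) Consider $N\geq 4$ particles on a line with non-zero pair potentials satisfying $\abs{V_{ij}(z)}\preceq \brac{z}^{-2-\delta}$, $\delta>0$. Assume that every subsystem of $N-1$ particles is nonnegative, and that its essential spectrum is still $[0,\infty)$ when the kinetic energy is multiplied by $1-\epsilon$, for some $\epsilon\in(0,1)$. Then the discrete spectrum of the $N$-particle operator is finite.
\end{theorem}

In the other direction, Nishida and Son \cite{NS} studied a zero-range model of five bosons on a line with a resonant four-body force and no other interaction. They predicted an infinite sequence of bound states whose sizes grow by a factor of about $12.4$ from one to the next. The table of predicted effects in the introduction of \cite{BBV} lists two that lacked a proof: this one, and Nishida's effect for four bosons in the plane \cite{Ni}. Rau and Schulz \cite{RS} have since proved that there are infinitely many bound states in the planar case with pure three-body forces. We know of no earlier proof for the line, even of the infinitude of the spectrum.

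\medskip

Our method comes from the work of Graves-McCleary and Saloff-Coste \cite{GMSC} on heat kernels of Schr\"odinger operators on parabolic manifolds. They remove a potential in stages, by successive Doob transforms with positive solutions called profiles. The transformed space has good geometry, as one checks on remote and anchored balls in the manner of \cite{GSC}, and the growth of the final profile is decided by whether the operator is critical.

A many-body potential does not decay at infinity, so the results of \cite{GMSC} do not apply to it. The scheme can, however, be run by induction over the subsystems. On a remote ball, the transform by the profiles of the smaller clusters leaves only a potential that decays faster than quadratically. The configuration space of a triple is a plane, which is parabolic, and this forces its profile to vary slowly. The profile of a quadruple then looks from afar like $\abs{x}^{-1}$ in the critical case and like a constant otherwise (Theorem \ref{profiles}). In Section \ref{limitsection} we deduce that the five-body operator converges, under dilation, to the zero-range model. In Section \ref{mainsection} we pass from this to the individual eigenvalues.

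\subsection{Setting: Five Particles on a Line}

Fix masses $m_1,\dots,m_5>0$ with sum $M$, and give $\Real^5$ the inner product $\sum m_ix_iy_i$. A \textbf{cluster} is a set $C\subseteq\set{1,\dots,5}$ with at least two elements. Its configuration space is
$$X^C=\Big\{x\in\Real^5\colon x_i=0\textrm{ for }i\notin C,\ \sum m_ix_i=0\Big\},$$
of dimension $\abs{C}-1$. We write $x^C$ for the orthogonal projection of $x$ on $X^C$. Thus $x^C=0$ exactly when the coordinates $x_i$, $i\in C$, are all equal.

For each cluster let $V_C$ be a measurable function on $X^C$, possibly zero, with
\begin{equation}\label{decay}
\abs{V_C(x)}\preceq\brac{x}^{-2-\delta}
\end{equation}
for some $\delta>0$. For $R>0$ define, on $L^2(X^C)$,
$$H^C_R=\Delta+\sum_{D\subseteq C}R^2V_D(Rx^D),\qquad H^C=H_1^C .$$
By dilation, $H^C_R$ is unitarily equivalent to $R^2H^C$. When $C=\set{1,\dots,5}$ we drop the superscript. So $X\cong\Real^4$, and $H$ is the operator $-\sum m_i^{-1}\partial_i^2+\sum V_C$ with the center of mass removed. The forms of $H$ and $H_R$ are denoted by $Q$ and $Q_R$. For $E>0$ we let $N(E)$ be the dimension of the spectral subspace of $H$ for $(-\infty,-E)$.

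\begin{definition}
Let $L=\Delta+V$ on $\Real^n$ with $V$ bounded. A \textbf{profile} of $L$ is a positive solution of $Lh=0$. The operator $L$ is \textbf{subcritical} if $L-q\geq0$ for some $q\in C_c^\infty(\Real^n)$ with $q\geq0$, $q\neq0$. It is \textbf{critical} if $L\geq 0$ and $L$ is not subcritical.
\end{definition}

Profiles lie in $W^{2,p}_\loc$ for all $p<\infty$, so they are $C^1$. We call a cluster $C$ critical when $H^C$ is. This is the meaning of ``resonant'' above.

\begin{definition}
The system is \textbf{admissible} if (\ref{decay}) holds, $H^C\geq0$ whenever $\abs{C}\leq4$, and every pair is critical and has an even potential. The particles are \textbf{identical} if the masses are equal and $V_{\pi C}(\pi x)=V_C(x)$ for every permutation $\pi$.
\end{definition}

A pair with zero potential is critical, so the situation of \cite{NS} is included. For identical particles the pair potentials are automatically even. In Sections \ref{profilesection}--\ref{mainsection} the system is assumed to be admissible. Systems with subcritical pairs, which are the subject of Theorem \ref{bbv}, are not studied here.

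\section{Doob's $h$-Transform with Muckenhoupt Weights}

Suppose that $h>0$ satisfies $(\Delta+V)h=Uh$ with $U$ and $V$ locally bounded. For compactly supported $g\in H^1$, integration by parts gives
\begin{equation}\label{doob}
\int\abs{\grad(hg)}^2+V(hg)^2=\int h^2\left(\abs{\grad g}^2+Ug^2\right).
\end{equation}
In particular, if $(\Delta+V)v=0$ then $(\Delta_{h^2}+U)(v/h)=0$. Recall that $(\Real^n,w\,dx)$ is \textbf{parabolic} if there are compactly supported $g_j$ that tend to $1$ locally and satisfy $\int w\abs{\grad g_j}^2\to0$.

\begin{lemma}\label{crit}
Let $V$ be bounded and $L=\Delta+V\geq0$. Then $L$ has a profile. If $h$ is any profile, $L$ is critical if and only if $(\Real^n,h^2dx)$ is parabolic. If $L$ is subcritical, then for each ball $B$ there is $c>0$ with $L\geq c\one_B$.
\end{lemma}

\noindent\textbf{Proof:} These are the Allegretto--Piepenbrink theorem and the ground state alternative, read through (\ref{doob}). See Murata \cite{Mu} and Pinchover and Tintarev \cite{PT}.\qed

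\begin{definition}
A weight $w$ on $\Real^n$ is an \textbf{$A_2$ weight} if $\sup_B\abs{B}^{-2}\int_Bw\int_Bw^{-1}<\infty$, where $B$ runs over all balls. The supremum is its \textbf{$A_2$ constant}.
\end{definition}

\begin{lemma}\label{a2}
Let $w$ be an $A_2$ weight and let $B$ be a ball of radius $t$. The following hold, with constants and an exponent $p>2$ that depend only on $n$ and the $A_2$ constant.

\noindent(i) For either sign, $\big(\abs{B}^{-1}\int_Bw^{\pm p/2}\big)^{2/p}\preceq\abs{B}^{-1}\int_Bw^{\pm1}$.

\noindent(ii) Smooth functions are dense in the space of $g\in W^{1,1}_\loc$ with $\int w(g^2+\abs{\grad g}^2)<\infty$. If such a $g$ is supported in $B$, then
$$\Big(\frac1{w(B)}\int w\abs{g}^p\Big)^{2/p}\preceq\frac{t^2}{w(B)}\int w\abs{\grad g}^2 .$$

\noindent(iii) If $g>0$ solves $(\Delta_w+U)g=0$ in $2B$ and $t^2\abs{U}\leq1$, then $\sup_Bg\preceq\inf_Bg$.

\noindent(iv) The space $(\Real^n,w\,dx)$ is parabolic if and only if $\int_1^\infty t\,dt/w(B(0,t))=\infty$.
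\end{lemma}

\noindent\textbf{Proof:} See \cite{CF} for (i), \cite{FKS,Ki} for (ii), and \cite{FKS,Gu} for (iii). By \cite{FKS} the measure $w\,dx$ satisfies volume doubling and the Poincar\'e inequality. The Gaussian heat kernel bounds of \cite{St} then give (iv).\qed

\medskip

We shall need a compactness statement in which the weight varies.

\begin{lemma}\label{weights}
Let $h_j^2$ be $A_2$ weights with bounded $A_2$ constants. Assume that $h_j>0$ converges locally in measure to $h$, where $0<h<\infty$ almost everywhere.

\noindent(i) We have $h_j\to h$ and $h_j^{-1}\to h^{-1}$ in $L^2_\loc$.

\noindent(ii) If $g_j\in W^{1,1}$ are supported in a fixed ball and $\int h_j^2\abs{\grad g_j}^2$ is bounded, then there is $g\in W^{1,1}$ such that, along a subsequence, $h_jg_j\to hg$ in $L^2$ and $h_j\grad g_j\to h\grad g$ weakly in $L^2$.
\end{lemma}

\noindent\textbf{Proof:} Fix a ball $B$. By Fatou's lemma, $\int_Bh_j^2$ and $\int_Bh_j^{-2}$ are bounded below. By the $A_2$ condition they are then bounded above. Lemma \ref{a2}(i) shows that $h_j^{\pm2}$ is uniformly integrable on $B$, and (i) follows from Vitali's theorem.

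In (ii), pass to a subsequence along which $h_j\grad g_j$ has a weak limit $Z$. By (i), $\grad g_j$ is bounded in $L^1$ and tends to $Z/h$ in distributions. By Rellich's theorem we may assume that $g_j\to g$ in $L^1$, and then $Z=h\grad g$. For a measurable set $G$,
$$\int_Gh_j^2g_j^2\leq\Big(\int h_j^2\abs{g_j}^p\Big)^{2/p}\Big(\int_Gh_j^2\Big)^{1-2/p}.$$
The first factor is bounded by Lemma \ref{a2}(ii). So $h_j^2g_j^2$ is uniformly integrable, and $h_jg_j\to hg$ in $L^2$.\qed

\section{Profiles and Criticality of the Subsystems}\label{profilesection}

\begin{definition}\label{regular}
Let $\abs{C}\leq4$. Put $\rho_C(x)=\abs{x}^{-1}$ if $C$ is a critical quadruple, and $\rho_C=1$ otherwise. A profile $\psi_C$ of $H^C$ is \textbf{regular} if $\psi_C^2$ is an $A_2$ weight on $X^C$ and there are constants $c_C(R)>0$ such that
$$\psi_{C,R}(x):=\psi_C(Rx)/c_C(R)\longrightarrow\rho_C(x)$$
locally in measure as $R\to\infty$.
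\end{definition}

\subsection{The Transform on Remote Balls}

Let $C$ be any cluster and let $x_0\in X^C\setminus\set{0}$. Group the particles of $C$ according to their position in $x_0$, and let $D_1,\dots,D_k$ be the groups with at least two elements. They are disjoint proper subsets of $C$, so the spaces $X^{D_j}$ are mutually orthogonal. If a cluster $D\subseteq C$ lies in none of the $D_j$, then $x_0^D\neq0$. We call a ball $B$ centered at $x_0$ \textbf{adapted} if $x^D\neq0$ on the closure of $2B$ for every such $D$. All small balls centered at $x_0$ are adapted.

\begin{lemma}\label{remote}
Assume that each cluster properly contained in $C$ has a regular profile. For an adapted ball $B$ set
$$h_{B,R}(x)=\prod_{j=1}^k\psi_{D_j,R}(x^{D_j}),\qquad h_B(x)=\prod_{j=1}^k\rho_{D_j}(x^{D_j}).$$
Then the $A_2$ constant of $h_{B,R}^2$ is bounded in $R$, and $h_{B,R}\to h_B$ locally in measure as $R\to\infty$. Moreover $H^C_Rh_{B,R}=U_Rh_{B,R}$, where $\abs{U_R}\preceq R^{-\delta}$ on $2B$.
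\end{lemma}

\noindent\textbf{Proof:} The factors depend on mutually orthogonal variables. A ball lies in a product of balls of comparable volume, over which the averages of $h_{B,R}^{\pm2}$ factor. Since $A_2$ constants are invariant under dilations and scalar multiples, the first claim follows. The second is immediate from Definition \ref{regular}.

By orthogonality again, $h_{B,R}$ is annihilated by $\Delta$ plus the potentials internal to the $D_j$. Hence $U_R$ is the sum of the remaining terms $R^2V_D(Rx^D)$. In these, $\abs{x^D}$ is bounded below on $2B$, and (\ref{decay}) applies.\qed

\subsection{Existence of Regular Profiles}

\begin{theorem}\label{profiles}
Every cluster with at most four particles has a regular profile.
\end{theorem}

\noindent\textbf{Proof:} Let $C$ be a pair. Symmetrizing a profile, we obtain an even profile $\psi$. Since $\int\abs{xV_C(x)}dx<\infty$, the equation $H^Cv=0$ has a solution that tends to $1$ and a solution asymptotic to $x$ as $x\to+\infty$. So either $\psi\asymp\brac{x}$ or $\psi$ has a positive limit. In the first case $\int\psi^{-2}<\infty$ and $(\Real,\psi^2dx)$ is not parabolic, which contradicts Lemma \ref{crit}. Thus $\psi$ has the same positive limit at both ends, and it is regular.

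Now let $n=\dim X^C$ be $2$ or $3$, assume the theorem for smaller clusters, and let $\psi$ be any profile of $H^C$. The proper subclusters are pairs and triples, so $h_B=1$ for every adapted ball. Let $m(R)$ be the mean of $\psi(Rx)$ over $1<\abs{x}<2$, and put $\psi_R(x)=\psi(Rx)/m(R)$.

\medskip

\noindent\textit{Step 1: limits of $\psi_R$.} Cover a compact annulus containing $\set{1\leq\abs{x}\leq2}$ by finitely many adapted balls centered in it. On each of them, $g_R=\psi_R/h_{B,R}$ solves
$$\big(\Delta_{h_{B,R}^2}+U_R\big)g_R=0\quad\textrm{in }2B.$$
By Lemma \ref{a2}(iii), for large $R$ the function $g_R$ is comparable on $B$ to a constant $a_B(R)$. Since $h_{B,R}\to1$ in measure, the constants of two overlapping balls are comparable. The annulus is connected, so all the $a_B(R)$ are comparable. Lemma \ref{weights}(i) and the choice of $m(R)$ then show that $a_B(R)\asymp1$. Thus, uniformly for large $R$,
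\begin{equation}\label{local}
\psi_R\asymp h_{B,R}\quad\textrm{on }B.
\end{equation}
For $\xi\in C_c^\infty(B)$ the equation gives
$$\int h_{B,R}^2\abs{\grad(\xi g_R)}^2=\int\psi_R^2\left(\abs{\grad\xi}^2-U_R\xi^2\right)\preceq1 .$$
By Lemma \ref{weights} and a diagonal argument, every sequence $R_j\to\infty$ has a subsequence along which $\psi_{R_j}$ converges in $L^2_\loc(X^C\setminus\set{0})$. The same lemma lets us pass to the limit in
$$\int (h_{B,R}\grad g_R)\cdot (h_{B,R}\grad\xi)=O(R^{-\delta}).$$
So the limit is harmonic on $X^C\setminus\set{0}$. It is positive by (\ref{local}).

\medskip

\noindent\textit{Step 2: there is only one limit.} If $n=2$, a positive harmonic function on the punctured plane is constant, so $\psi_R\to1$.

If $n=3$, the theorems of B\^ocher and Liouville show that each limit has the form $1-b+bc_0\abs{x}^{-1}$ with $b\in[0,1]$. Here $1/c_0$ is the mean of $\abs{x}^{-1}$ over $1<\abs{x}<2$. Put $b(R)=2-2m(2R)/m(R)$. If $\psi_{R_j}$ converges to the limit with parameter $b$, then locally uniformly in $t>0$,
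\begin{equation}\label{flow}
\frac{m(tR_j)}{m(R_j)}\to1-b+\frac bt,\qquad b(tR_j)\to\frac{b}{b+t(1-b)} .
\end{equation}
In particular $b(R_j)\to b$.

Suppose that some limit has $b<1$, and let $0<\epsilon<1$. By (\ref{flow}) with $t$ large, there are arbitrarily large $R$ such that $b(\cdot)\leq\epsilon$ on $[R,2R]$. Also, for all large $R$, the inequality $b(R)\leq\epsilon$ implies $b(2R)\leq\epsilon$. Otherwise (\ref{flow}) with $t=2$ would produce a number $b'\in[0,\epsilon]$ with $b'/(2-b')\geq\epsilon$, which is impossible. Hence $b(R)\leq\epsilon$ for all large $R$, and so $b(R)\to0$.

Therefore either all limits have $b=0$ or all have $b=1$. In both dimensions we have found $\kappa\in\set{0,1}$, with $\kappa=0$ if $n=2$, such that
$$\psi_R\to \textrm{const}\cdot\abs{x}^{-\kappa},\qquad m(2R)/m(R)\to2^{-\kappa}.$$

\medskip

\noindent\textit{Step 3: the $A_2$ condition.} By (\ref{local}) and Lemma \ref{weights}(i), for large $j$,
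\begin{equation}\label{annuli}
\int_{2^j<\abs{x}<2^{j+1}}\psi^{\pm2}\asymp2^{jn}m(2^j)^{\pm2}.
\end{equation}
The ratio of consecutive terms on the right tends to $2^{n\mp2\kappa}\geq2$. So (\ref{annuli}) also holds with the annulus replaced by $B(0,2^{j+1})$. This gives the $A_2$ bound for balls centered at $0$. For any fixed $\epsilon>0$ it then holds for all balls $B(x,t)$ with $t\geq\epsilon\abs{x}$.

Let $t<\epsilon\abs{x}$, with $\epsilon$ small. If $R=\abs{x}$ is large, $R^{-1}B(x,t)$ lies in one of the balls of Step 1, and the bound follows from (\ref{local}) and Lemma \ref{remote}. The remaining balls lie in a compact set, on which $\psi\asymp1$.

\medskip

\noindent\textit{Step 4: the value of $\kappa$.} Let $n=3$. By Step 3, the $\psi^2dx$-measure of $B(0,t)$ is $t^{3-2\kappa+o(1)}$. By Lemma \ref{a2}(iv), the space $(X^C,\psi^2dx)$ is parabolic exactly when $\kappa=1$. By Lemma \ref{crit}, this is the case exactly when $C$ is critical.\qed

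\medskip

\noindent\textbf{Remark:} The constants $c_C(R)$ need not behave like powers of $R$. For instance, when the pair potentials vanish, the profile of a subcritical triple is comparable to $\log\brac{x}$; see \cite{GMSC} and the references there. Such factors will play no role, since multiplying a weight by a constant does not change its Laplacian.

\section{The Zero-Range Limit}\label{limitsection}

Let $\mc C$ be the set of critical quadruples. For the quadruple $A$ that omits particle $i$, let $e_A\in X$ be the unit vector in the direction of $\mathbf e_i-(m_i/M)(1,\dots,1)$, where $\mathbf e_i$ is the $i$th coordinate vector. It spans the line $\set{x^A=0}$. If $A'$ omits particle $j\neq i$, a direct computation gives
\begin{equation}\label{angles}
e_A\cdot e_{A'}=-\sin\gamma_{AA'},\qquad \gamma_{AA'}:=\arcsin\sqrt{\frac{m_im_j}{(M-m_i)(M-m_j)}}\in\Big(0,\frac\pi2\Big).
\end{equation}

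We describe the zero-range model by a weighted form, in the spirit of Albeverio, H\o egh-Krohn and Streit \cite{AHS}. Choose a positive function $\rho$ that is homogeneous of degree $-1$, is smooth away from the origin and the lines $\Real e_A$, $A\in\mc C$, and equals $\abs{x^A}^{-1}$ in a conic neighborhood of each of these lines. We compute $\Delta\rho$ pointwise off the lines, so it vanishes near them. Let $\mc F$ be the space of functions $u=\rho g$, where $g\in W^{1,1}$ has compact support in $X\setminus\set{0}$ and $\rho g,\rho\grad g\in L^2$. Put
$$Q_\infty(\rho g)=\int\rho^2\abs{\grad g}^2+(\rho\Delta\rho)g^2 .$$
If $B\subset X$ is adapted, then $h_B=\abs{x^A}^{-1}$ when $B$ is centered on a line $\Real e_A$ with $A\in\mc C$, and $h_B=1$ otherwise. In both cases $\rho/h_B$ is smooth on $B$, and integration by parts gives
\begin{equation}\label{limitlocal}
Q_\infty(h_Bg)=\int h_B^2\abs{\grad g}^2\qquad\textrm{if }\operatorname{supp} g\subset B.
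\end{equation}
Formula (\ref{ims}) holds for $Q_\infty$, so $Q_\infty$ does not depend on the choice of $\rho$.

\subsection{Convergence of the Forms}

Fix a sequence $R_n\to\infty$. We call a sequence $u_n\in H^1(X)$ \textbf{controlled} if the $u_n$ are supported in a fixed compact subset of $X\setminus\set{0}$ and both $\norm{u_n}$ and $Q_{R_n}(u_n)$ are bounded above. The next statement is a local version of convergence in the sense of Mosco \cite{Mo}.

\begin{proposition}\label{mosco}
(i) Every controlled sequence has a subsequence that converges in $L^2$. If $u_n$ is controlled and $u_n\to u$ in $L^2$, then $u\in\mc F$ and $Q_\infty(u)\leq\liminf Q_{R_n}(u_n)$.

\noindent(ii) For $\phi\in\rho\,C_c^\infty(X\setminus\set{0})$ there is a controlled sequence $\phi_n$, supported in $\operatorname{supp}\phi$ and converging to $\phi$ in $L^2$, such that $Q_{R_n}(u_n,\phi_n)\to Q_\infty(u,\phi)$ for every controlled sequence $u_n\to u$.
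\end{proposition}

\noindent\textbf{Proof:} (i) Take finitely many adapted balls $B_j$ and functions $\xi_j\in C_c^\infty(B_j)$ with $\sum\xi_j^2=1$ near the supports of the $u_n$. Write $\xi_ju_n=h_{B_j,R_n}g_{j,n}$. By (\ref{ims}), (\ref{doob}) and Lemma \ref{remote},
$$Q_{R_n}(u_n)=\sum_j\int h_{B_j,R_n}^2\abs{\grad g_{j,n}}^2-\int\sum_j\abs{\grad\xi_j}^2u_n^2+o(1).$$
So each weighted energy on the right is bounded, and Lemma \ref{weights}(ii) gives a convergent subsequence. The inequality follows from weak lower semicontinuity of the $L^2$ norm, together with (\ref{limitlocal}) and (\ref{ims}) for $Q_\infty$.

(ii) First let $\phi=h_Bg$ with $B$ adapted and $g\in C_c^\infty(B)$, and put $\phi_n=h_{B,R_n}g$. This sequence is controlled and tends to $\phi$. Choose the partition above so that $B_1=B$ and $\xi_1=1$ near $\operatorname{supp}g$. Then
$$Q_{R_n}(u_n,\phi_n)=\int(h_{B,R_n}\grad g_{1,n})\cdot(h_{B,R_n}\grad g)+o(1).$$
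By Lemma \ref{weights}, the first factor tends weakly to $h_B\grad(\xi_1u/h_B)$ and the second tends strongly to $h_B\grad g$. The limit is therefore $Q_\infty(u,\phi)$.

A general $\phi$ is a finite sum of such functions, and we add the corresponding sequences. The sum is controlled because, by the case just treated, its cross terms converge.\qed

\subsection{The Angular Operator}

Let $S$ be the unit sphere of $X$ and $\Delta_S\geq0$ its Laplacian. Let $\Lambda$ be the self-adjoint operator on $L^2(S)$ with the closed form
$$\rho g\longmapsto\int_S\rho^2\abs{\grad g}^2+\rho(\Delta_S\rho+\rho)g^2 .$$
It is bounded below. It has compact resolvent, by Lemma \ref{weights}(ii) applied in local charts with a fixed weight. Let $\lambda_k$ be its eigenvalues and $\Phi_k$ an orthonormal basis of eigenfunctions. If $\mc C=\emptyset$, then $\Lambda=\Delta_S+1$.

The \textbf{modes} $v_k$ of a function $u$ are defined by $u(r\omega)=r^{-1}\sum_kv_k(s)\Phi_k(\omega)$. In polar coordinates we find, for $u\in\mc F$,
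\begin{equation}\label{modes}
Q_\infty(u)=\sum_k\int\left(v_k'^2+\lambda_kv_k^2\right)ds,\quad \int\frac{u^2}{r^2}=\sum_k\int v_k^2\,ds,\quad\int u^2=\sum_k\int e^{2s}v_k^2\,ds .
\end{equation}

The low eigenvalues of $\Lambda$ are given by two linear systems for a vector $(q_A)_{A\in\mc C}$:
\begin{align}
\sigma\sinh\frac{\pi\sigma}2\;q_A&=\sum_{A'\neq A}\frac{\cosh\sigma\gamma_{AA'}}{\cos\gamma_{AA'}}\,q_{A'},\label{even}\\
\cosh\frac{\pi\sigma}2\;q_A&=-\sum_{A'\neq A}\frac{\sinh\sigma\gamma_{AA'}}{\sigma\cos\gamma_{AA'}}\,q_{A'}.\label{odd}
\end{align}
Let $\theta_A$ be the distance to $e_A$ on $S$, and put
$$G_A^+=\frac{\cosh\sigma(\frac\pi2-\theta_A)}{\sin\theta_A},\qquad G_A^-=\frac{\sinh\sigma(\frac\pi2-\theta_A)}{\sigma\sin\theta_A}.$$
At $\sigma=0$ these expressions are defined by continuity.

\begin{lemma}\label{angular}
Let $\lambda=-\sigma^2<1$, where $\sigma>0$ or $\sigma\in i[0,1)$. The kernel of $\Lambda-\lambda$ is spanned by the functions $\sum q_AG_A^+$ with $q$ solving (\ref{even}) and the functions $\sum q_AG_A^-$ with $q$ solving (\ref{odd}).
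\end{lemma}

\noindent\textbf{Proof:} The operator $\Lambda$ commutes with $\omega\mapsto-\omega$, so we may consider an eigenfunction $\Phi$ that is even or odd. The distribution $(\Delta_S+1-\lambda)\Phi$ is supported at the poles $\pm e_A$, $A\in\mc C$, and lies in $H^{-2}(S)$. Since $\dim S=3$, it is a combination of Dirac masses.

Off the poles, $(\Delta_S+1)(f(\theta_A)/\sin\theta_A)=-f''(\theta_A)/\sin\theta_A$. Hence $(\Delta_S+1-\lambda)G_A^\pm$ is a non-zero multiple of $\delta_{e_A}\pm\delta_{-e_A}$. As $\Delta_S+1-\lambda$ is invertible, $\Phi=\sum q_AG_A^\pm$ for some $q$.

For any function $\Phi$ of this form, $g=\Phi/\rho$ is Lipschitz. Near $e_A$ we have $\rho=1/\sin\theta_A$ and
$$\Phi=\frac{a_A}{\theta_A}+b_A+O(\theta_A),\qquad\frac{\partial g}{\partial\theta_A}=b_A+O(\theta_A).$$
The flux of $\rho^2\grad g$ through a small sphere about $e_A$ thus tends to $4\pi b_A$. By Green's formula, $\Phi$ lies in the kernel of $\Lambda-\lambda$ if and only if all the $b_A$ vanish. By (\ref{angles}), $\theta_{A'}(e_A)=\pi/2+\gamma_{AA'}$, and the conditions $b_A=0$ become (\ref{even}) and (\ref{odd}).\qed

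\medskip

For equal masses, every $\gamma_{AA'}$ equals $\gamma=\arcsin\frac14$. The function $\sigma\sinh(\pi\sigma/2)/\cosh\gamma\sigma$ increases strictly from $0$ to $\infty$ on $\sigma\geq0$. So the equation
\begin{equation}\label{sigma}
\sigma\sinh\frac{\pi\sigma}2=\frac{16}{\sqrt{15}}\cosh\Big(\sigma\arcsin\frac14\Big)
\end{equation}
has a unique positive root. We call it $\sigma_0$; numerically $\sigma_0\approx1.247$. A function is called \textbf{symmetric} if it is invariant under all permutations of the particles.

\begin{lemma}\label{gap}
Assume that the masses are equal and all five quadruples are critical. On symmetric functions, $\Lambda$ has the simple eigenvalue $-\sigma_0^2$, with eigenfunction $\sum_AG_A^+$, and all its other eigenvalues are greater than $1$. On the orthogonal complement of the symmetric functions, all its eigenvalues are positive.
\end{lemma}

\noindent\textbf{Proof:} Permutations permute the vectors $e_A$. So in Lemma \ref{angular}, symmetric functions correspond to constant $q$, and their complement to $\sum q_A=0$.

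Let $q\neq0$ be constant. For $\sigma>0$, (\ref{even}) is (\ref{sigma}), while the two sides of (\ref{odd}) have opposite signs. For $\sigma=i\tau$ the equations read
$$\tau\sin\frac{\pi\tau}2+\frac{16}{\sqrt{15}}\cos\gamma\tau=0,\qquad\cos\frac{\pi\tau}2+\frac{16}{\sqrt{15}}\frac{\sin\gamma\tau}\tau=0 .$$
Both left sides are positive for $0\leq\tau\leq1$. This excludes $0\leq\lambda<1$. It also excludes an odd eigenfunction with $\lambda=1$: since $\Delta_S$ is invertible on odd functions, the proof of Lemma \ref{angular} still applies.

If $\Phi$ is an even symmetric eigenfunction with $\lambda=1$, then $\Delta_S\Phi$ is a multiple of the sum of the ten Dirac masses. Its integral is zero, so $\Phi$ is constant. The condition $b_A=0$ then gives $\Phi=0$.

If $\sum q_A=0$ and $q\neq0$, the equations read
$$\sigma\sinh\frac{\pi\sigma}2=-\frac{\cosh\gamma\sigma}{\cos\gamma},\qquad\cosh\frac{\pi\sigma}2=\frac{\sinh\gamma\sigma}{\sigma\cos\gamma}.$$
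The first has no root $\sigma\geq0$. Neither has the second, because $\sigma^{-1}\sinh\gamma\sigma\leq\gamma\cosh\gamma\sigma$ and $\gamma<\cos\gamma$.\qed

\section{Eigenvalues Near Zero: Main Results}\label{mainsection}

\subsection{The Counting Function}

By a \textbf{sector} we mean the range of an orthogonal projection that is a linear combination of permutations preserving the masses and the potentials. The whole space is a sector. Such a projection commutes with $H_R$, with $\Lambda$, and with multiplication by radial functions.

\begin{proposition}\label{shells}
Restrict $H$ and $\Lambda$ to a sector. Then
$$\lim_{E\to0}\frac{N(E)}{\abs{\log E}}=\frac1{2\pi}\sum_{\lambda_k<0}\sqrt{-\lambda_k},$$
and $H\geq-c\abs{x}^{-2}$ for some $c$. If all the $\lambda_k$ are positive, then $H$ has finitely many negative eigenvalues, and $H\geq-c\one_B$ for some $c$ and some ball $B$ centered at $0$.
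\end{proposition}

\noindent\textbf{Proof:} Consider the quotient $Q(u)/\int r^{-2}u^2$ on functions that vanish outside the shell $\set{a<s<a+L}$. After dilation, this is the quotient for $Q_R$, $R=e^a$, on the shell $\set{0<s<L}$. By (\ref{modes}), the eigenvalues of the corresponding quotient for $Q_\infty$ are
\begin{equation}\label{list}
\lambda_k+(\pi l/L)^2,\qquad l=1,2,\dots
\end{equation}

\noindent\textbf{Claim:} For each $j$, the $j$th eigenvalue on the shell tends to the $j$th smallest number in (\ref{list}) as $a\to\infty$.

\noindent\textbf{Proof of Claim:} Approximate the first $j$ eigenfunctions of the limit problem by functions $\rho g$ with $g$ smooth and supported in the open shell. Apply Proposition \ref{mosco}(ii) to these, and project on the sector. The matrices of the two forms on the resulting functions converge, so the min-max principle bounds the upper limit.

It follows that the first $j$ orthonormal eigenfunctions for $Q_{R_n}$ are controlled sequences. By Proposition \ref{mosco}(i) they have subsequential limits, which are again orthonormal. Applying the inequality in (i) to their linear combinations bounds the lower limit.\qed

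\medskip

Fix $L>1$, put $\epsilon=\pi^2/(4L)$, and let $a$ be large. In the region $a<s<\frac12\log(\epsilon/E)$ we have $E\leq\epsilon r^{-2}$. This region contains $\abs{\log E}/(2L)-O(1)$ disjoint shells of length $L$. By the claim, each has at least
$$\sum_{\lambda_k<0}\Big(\frac L\pi(-\epsilon-\lambda_k)_+^{1/2}-1\Big)$$
eigenvalues below $-\epsilon$. On the span of all the corresponding eigenfunctions, $Q(u)+E\norm{u}^2$ is negative definite. Letting $E\to0$ and then $L\to\infty$ gives the lower bound for $N(E)$.

For the upper bound choose radial Lipschitz functions $\zeta_j$, $j\geq0$, with $\sum\zeta_j^2=1$. We take $\zeta_0$ supported in $\{s\leq a+\sqrt L\}$ and, for $j\geq1$, $\zeta_j$ supported in
$$a+(j-1)L\leq s\leq a+jL+\sqrt L .$$
Using the sine and cosine of a linear function of $s$ on each overlap, we get $\sum\abs{\grad\zeta_j}^2\leq\epsilon r^{-2}\one_{\set{s>a}}$. By (\ref{ims}),
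\begin{equation}\label{split}
Q(u)+E\norm{u}^2\geq\sum_{j\geq0}\Big(Q(\zeta_ju)+\int\big(E-\epsilon r^{-2}\one_{\set{s>a}}\big)(\zeta_ju)^2\Big).
\end{equation}
Hence $N(E)$ is at most the sum of the negative indices of the forms on the right. The form with $j=0$ has a bounded potential on a ball, so its index is bounded independently of $E$. By the claim, if $a$ is large, each of the others has index at most
$$\frac{L+\sqrt L}\pi\sum_k(\epsilon-\lambda_k)_+^{1/2}.$$
Moreover it is nonnegative once $Er^2\geq\epsilon+1-\min\lambda_k$ on its shell. So at most $\abs{\log E}/(2L)+O(1)$ of these forms contribute. Letting $E\to0$ and then $L\to\infty$ gives the upper bound.

Finally take $E=0$ in (\ref{split}). Each term is at least $-c\int r^{-2}(\zeta_ju)^2$, so $H\geq-c\abs{x}^{-2}$. If $\min\lambda_k>0$, choose $L$ so that $\epsilon<\min\lambda_k$. For large $a$ all terms with $j\geq1$ are then nonnegative, and the last two assertions follow.\qed

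\begin{corollary}\label{four}
Consider a system of four particles satisfying (\ref{decay}), whose pairs are critical with even potentials and whose triples are nonnegative. Its Hamiltonian is bounded below by $-c\one_B$ for some $c$ and some ball $B$.
\end{corollary}

\noindent\textbf{Proof:} Theorem \ref{profiles} applies to the pairs and triples. The proof of Proposition \ref{mosco} then applies on the three-dimensional configuration space, with $\rho=h_B=1$ and $Q_\infty(u)=\int\abs{\grad u}^2$. In (\ref{list}) the $\lambda_k$ are now the eigenvalues of $\Delta_{S^2}+\frac14$, which are positive. We conclude as above.\qed

\begin{theorem}\label{count}
For an admissible system with arbitrary masses,
$$\lim_{E\to0}\frac{N(E)}{\abs{\log E}}=\frac1{2\pi}\sum_{\sigma>0}\sigma\,d(\sigma),$$
where $d(\sigma)$ is the sum of the dimensions of the solution spaces of (\ref{even}) and (\ref{odd}). The limit is positive if and only if at least two quadruples are critical. If no quadruple is critical, $H$ has finitely many negative eigenvalues.
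\end{theorem}

\noindent\textbf{Proof:} The formula follows from Proposition \ref{shells} and Lemma \ref{angular}. If $\mc C=\emptyset$ then $\Lambda\geq1$, which gives the last statement. If $\abs{\mc C}=1$, the right sides of (\ref{even}) and (\ref{odd}) vanish, so $d(\sigma)=0$ for $\sigma>0$.

Let $\abs{\mc C}\geq2$. The largest eigenvalue of the symmetric matrix on the right of (\ref{even}) is continuous in $\sigma$ and positive at $\sigma=0$. It is $o(e^{\pi\sigma/2})$ as $\sigma\to\infty$, because $\gamma_{AA'}<\pi/2$. So it equals $\sigma\sinh(\pi\sigma/2)$ for some $\sigma>0$.\qed

\medskip

\noindent\textbf{Remark:} When exactly one quadruple is critical, we obtain $N(E)=o(\abs{\log E})$ but do not claim that $N(E)$ is bounded. This case does not arise for identical particles.

\subsection{The Geometric Law}

The asymptotics of $N(E)$ do not determine the ratio of consecutive eigenvalues. For that we study the eigenfunctions.

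\begin{lemma}\label{solutions}
Let $R_n\to\infty$, $\mu_n\to\mu\geq0$ and $F\in L^2(X)$. Suppose that $(H_{R_n}+\mu_n^2)u_n=F$ and that $u_n$ is bounded in $L^2_\loc(X\setminus\set{0})$. Then a subsequence converges in $L^2_\loc(X\setminus\set{0})$. The modes $v_k$ of the limit and $f_k$ of $F$ satisfy
$$-v_k''+(\lambda_k+\mu^2e^{2s})v_k=e^{2s}f_k .$$
\end{lemma}

\noindent\textbf{Proof:} For radial $\chi\in C_c^\infty(X\setminus\set{0})$ we have
$$Q_{R_n}(\chi u_n)=\int\chi^2u_n(F-\mu_n^2u_n)+\abs{\grad\chi}^2u_n^2 ,$$
so $\chi u_n$ is controlled. Proposition \ref{mosco}(i) and a diagonal argument give a limit $u$. Let $\phi$ be as in Proposition \ref{mosco}(ii), with $\chi=1$ near its support. Testing the equation against $\phi_n$ gives $Q_\infty(\chi u,\phi)=\int(F-\mu^2u)\phi$. By density we may take $\phi=r^{-1}f(s)\Phi_k$ with $f\in C_c^\infty(\Real)$, and (\ref{modes}) gives the equation for $v_k$.\qed

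\medskip

In the next two lemmas the particles are identical and the quadruples are critical. We work in the symmetric sector. By Lemma \ref{gap} we may write $\lambda_0=-\sigma_0^2$ and $\lambda_k=\tau_k^2$ for $k\geq1$, where $1<\tau_1\leq\tau_2\leq\cdots$. Fix
$$0<\eta<\min(1,\tau_1-1).$$
For a function $u$, put $M_0=\int_{s<1}u^2$ and $M_j=\int_{j<s<j+1}u^2$ for $j\geq1$. The following is a three-annulus lemma of the kind used by L.~Simon \cite{Si}.

\begin{lemma}\label{three}
There is an integer $J\geq1$ with the following property. If $u$ is symmetric, $E>0$, $(H+E)u=0$ and $J\leq j\leq\frac12\log(1/E)-J$, then
$$M_j\leq\frac12\max_{\abs{i}\leq J}e^{-2\eta\abs{i}}M_{j+i}.$$
\end{lemma}

\noindent\textbf{Proof:} Suppose that for each $J=n$ there is a counterexample, with index $j_n\geq n$. Dilate it by $R_n=e^{j_n}$, and normalize the result $u_n$ by $\int_{0<s<1}u_n^2=1$. Then $(H_{R_n}+\mu_n^2)u_n=0$ with $\mu_n\leq e^{-n}$, and
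$$\int_{i<s<i+1}u_n^2\leq2e^{2\eta\abs{i}}\qquad\textrm{for }\abs{i}\leq n.$$
Lemma \ref{solutions} gives a non-zero limit whose modes satisfy $v_k''=\lambda_kv_k$ and
$$\int_i^{i+1}e^{2s}v_k^2\,ds\leq2e^{2\eta\abs{i}}\qquad\textrm{for all }i\in\mathbf Z .$$
The mode $v_0$ is a sinusoid. Since $\eta<1$, letting $i\to+\infty$ shows that $v_0=0$. For $k\geq1$ we have $v_k=c_+e^{\tau_ks}+c_-e^{-\tau_ks}$. Letting $i\to+\infty$ gives $c_+=0$. Since $\eta<\tau_k-1$, letting $i\to-\infty$ gives $c_-=0$. So the limit is zero, a contradiction.\qed

\medskip

By Proposition \ref{shells}, the negative spectrum of $H$ in the symmetric sector is an infinite sequence of eigenvalues $-E_1\leq-E_2\leq\cdots$ tending to $0$. Let $u_n$ be orthonormal eigenfunctions, and put
$$R_n=E_n^{-1/2},\qquad U_n(x)=R_n^2u_n(R_nx).$$
Then $\norm{U_n}=1$ and $(H_{R_n}+1)U_n=0$. Let $K_\nu$ denote the modified Bessel function of the second kind, and define
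\begin{equation}\label{universal}
U(r\omega)=c\,\frac{K_{i\sigma_0}(r)}r\sum_A\frac{\cosh\sigma_0(\frac\pi2-\theta_A(\omega))}{\sin\theta_A(\omega)},
\end{equation}
with $c>0$ chosen so that $\norm{U}=1$.

\begin{lemma}\label{tight}
The signs of the $u_n$ can be chosen so that $U_n\to U$ in $L^2(X)$.
\end{lemma}

\noindent\textbf{Proof:} We first show that $U_n$ does not concentrate at the origin. The $u_n$ tend weakly to $0$ and are bounded in $H^1$, so
$$\alpha_n:=\int_{s<J}u_n^2\to0 .$$
Let $j_n=\lfloor\log R_n\rfloor$ and $w_j=\alpha_ne^{-2\eta j}+e^{-2\eta(j_n-j)}$. Note that $w_{j+i}\leq e^{2\eta\abs{i}}w_j$. Let $\mc M$ be the maximum of $M_j/w_j$ over $0\leq j\leq j_n$, for the function $u_n$.

If the maximum is attained with $J\leq j\leq j_n-J$, Lemma \ref{three} gives $\mc M\leq\mc M/2$. Otherwise it is attained with $j<J$, where $M_j\leq\alpha_n$, or with $j>j_n-J$, where $M_j\leq1$. In all cases $\mc M\leq e^{2\eta J}$. Summing over $j$, we obtain
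$$\int_{s<-T}U_n^2\preceq\alpha_n+e^{-2\eta T}\qquad(T\geq1).$$

Next let $\chi$ be a radial cutoff that equals $0$ for $r\leq T$ and $1$ for $r\geq2T$, with $\abs{\grad\chi}\leq2/T$. The inequality $H\geq-c\abs{x}^{-2}$ is invariant under dilation, so
$$\norm{\chi U_n}^2=\int\abs{\grad\chi}^2U_n^2-Q_{R_n}(\chi U_n)\preceq T^{-2}.$$

These two bounds and Lemma \ref{solutions} show that $\set{U_n}$ is precompact in $L^2(X)$. The modes of any limit satisfy $v_k''=(\lambda_k+e^{2s})v_k$ and $\int e^{2s}v_k^2\,ds<\infty$. Integrability at $+\infty$ forces $v_k$ to be a multiple of $K_{\sqrt{\lambda_k}}(e^s)$. For $k\geq1$ this function is comparable to $e^{-\tau_ks}$ as $s\to-\infty$, and $\tau_k>1$, so $v_k=0$. The only possible limits are therefore $\pm U$.\qed

\medskip

We can now prove the main theorem.

\begin{theorem}\label{main}
Consider an admissible system of five identical particles on a line.

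\noindent\textbf{(i)} If the four-particle subsystem is subcritical, then $H$ has finitely many negative eigenvalues.

\noindent\textbf{(ii)} If the four-particle subsystem is critical, then $H$ has infinitely many negative eigenvalues $-E_1\leq-E_2\leq\cdots$, and
$$\lim_{n\to\infty}\frac{E_n}{E_{n+1}}=e^{2\pi/\sigma_0},$$
where $\sigma_0$ is the positive root of (\ref{sigma}). All but finitely many of these eigenvalues are simple and have symmetric eigenfunctions. With a suitable choice of signs, the normalized eigenfunctions $u_n$ satisfy $E_n^{-1}u_n(E_n^{-1/2}\,\cdot\,)\to U$ in $L^2(X)$, where $U$ is given by (\ref{universal}).
\end{theorem}

\noindent\textbf{Proof:} Part (i) is contained in Theorem \ref{count}. In part (ii), Lemma \ref{gap} and Proposition \ref{shells} show that the complement of the symmetric sector contributes finitely many negative eigenvalues. So we may work in the symmetric sector. In view of Lemma \ref{tight}, it remains to prove that
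$$\mu_n:=(E_{n+1}/E_n)^{1/2}\longrightarrow\mu_*:=e^{-\pi/\sigma_0}.$$
This also gives simplicity for large $n$.

Put $k_\mu(s)=K_{i\sigma_0}(\mu e^s)$ and $k=k_1$. Then $k_\mu''=(\mu^2e^{2s}-\sigma_0^2)k_\mu$, and $k_\mu$ decays rapidly at $+\infty$. There are constants $c_1\neq0$ and $c_2$ such that
\begin{equation}\label{bessel}
k_\mu(s)=c_1\sin(\sigma_0s+\sigma_0\log\mu+c_2)+O(e^{2s})\qquad(s\to-\infty),
\end{equation}
and this expansion may be differentiated. Write $[f,g]=f'g-fg'$ for the Wronskian.

\medskip

\noindent\textit{Step 1: $\limsup\mu_n\leq\mu_*$.} We use orthogonality, as Case \cite{Ca} did for the inverse square potential. Suppose that $\mu_n\to\mu\in(0,1]$ along a subsequence. The functions $U_n$ and $U_{n+1}(\mu_n\,\cdot\,)$ are orthogonal. By Lemma \ref{tight}, so are $U$ and $U(\mu\,\cdot\,)$, that is,
$$\int e^{2s}kk_\mu\,ds=0 .$$
In particular $\mu\neq1$. Since $[k,k_\mu]'=(1-\mu^2)e^{2s}kk_\mu$, the Wronskian $[k,k_\mu]$ tends to $0$ at $-\infty$. By (\ref{bessel}) its limit there is $c_1^2\sigma_0\sin(\sigma_0\log\mu)$. So $\mu$ is a positive integer power of $\mu_*$, and $\mu\leq\mu_*$.

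\medskip

\noindent\textit{Step 2: $\liminf\mu_n\geq\mu_*$.} Suppose that $\mu_n\leq\mu_*-\epsilon$ along a subsequence, with $\epsilon>0$. The operator $H_{R_n}$ has no spectrum in $(-1,-\mu_n^2)$. So the resolvents $(H_{R_n}+\mu_*^2)^{-1}$ are uniformly bounded along this subsequence. Choose $f\in C_c^\infty(\Real)$ with
\begin{equation}\label{choice}
\int e^{2s}fk_{\mu_*}\,ds\neq0,
\end{equation}
and put $F=r^{-1}f(s)\Phi_0$ and $w_n=(H_{R_n}+\mu_*^2)^{-1}F$. Passing to a further subsequence, $w_n$ has a weak limit in $L^2(X)$. By Lemma \ref{solutions}, the mode $v=v_0$ of this limit satisfies
$$-v''+(\mu_*^2e^{2s}-\sigma_0^2)v=e^{2s}f,\qquad\int e^{2s}v^2\,ds<\infty .$$
Thus $v$ is a multiple of $k_{\mu_*}$ near $+\infty$, and $v$ and $v'$ are bounded near $-\infty$.

By self-adjointness, $\int FU_n=(\mu_*^2-1)\int w_nU_n$. Since $U_n\to U$ strongly, we may pass to the limit and obtain
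$$\int e^{2s}k\left(f+(1-\mu_*^2)v\right)ds=0 .$$
The integrand equals $[k,v]'$. Hence $[k,v]\to0$ at $-\infty$. Now $\sigma_0\log\mu_*=-\pi$, so by (\ref{bessel}) the function $k+k_{\mu_*}$ and its derivative tend to $0$ at $-\infty$. Therefore $[k_{\mu_*},v]$ also tends to $0$ at $-\infty$, and it vanishes near $+\infty$. But $[k_{\mu_*},v]'=e^{2s}fk_{\mu_*}$, which contradicts (\ref{choice}).\qed

\medskip

\noindent\textbf{Remark:} The sizes of consecutive bound states have limiting ratio $e^{\pi/\sigma_0}\approx12.4$, as predicted in \cite{NS}. Neither this number nor the function $U$ depends on the potentials.

\section{Applications and Examples}

The system of Nishida and Son is the simplest case of Theorem \ref{main}.

\begin{corollary}
Consider five identical bosons on a line that interact only through a four-body potential $V$ satisfying (\ref{decay}). If $\Delta+V$ is critical on $\Real^3$, there are infinitely many bound states, and $E_n/E_{n+1}\to e^{2\pi/\sigma_0}$.
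\end{corollary}

\noindent\textbf{Proof:} The free Laplacian is critical on $\Real$ and nonnegative on $\Real^2$, so the system is admissible.\qed

\medskip

One may take $V=-\frac{\pi^2}4\one_{\set{\abs{x}<1}}$. Its profile is $\abs{x}^{-1}\sin(\pi\abs{x}/2)$ in the unit ball and $\abs{x}^{-1}$ outside, so it is critical by Lemma \ref{crit}.

\subsection{Existence of the Effect with Pair Forces Alone}

It is natural to ask whether many-body forces are essential. We show that they are not. The construction uses rapidly oscillating pair potentials that act, at third order, like a three-body potential. A similar device is known for spin systems as a perturbation gadget \cite{KKR}.

In this subsection the masses equal $1$ and $x_{ij}=x_i-x_j$. We work on $X^{\set{1,\dots,N}}$ with $N=3$ or $4$. For a symmetric three-body potential $P$ put
$$q_P(g)=\int\abs{\grad g}^2+\sum_{\abs{T}=3}P(x^T)g^2 .$$
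Given $d>0$, let $I$ be the indicator function of $\set{\max\abs{x_{ij}}\leq2d}$ in the three-particle space, and set $\norm{g}_*^2=q_I(g)$.

\begin{lemma}\label{gadget}
Let $b_1,\dots,b_L\in C_c^\infty(-d,d)$ be even and let $\nu\geq1$. Define
$$a(z)=\nu^{-2/3}\sum_lb_l(z)\cos(l\nu z),\qquad V=2(a''+a'^2),\qquad h=\exp\sum_{i<j}a(x_{ij}),$$
\begin{equation}\label{cubes}
P=-3\sum_ll^2\,b_l(x_{12})b_l(x_{13})b_l(x_{23}).
\end{equation}
Then a pair with potential $V(x_{12})$ is critical. For $N=3,4$, the form $Q_V$ of $\Delta+\sum_{i<j}V(x_{ij})$ satisfies
$$\abs{Q_V(hg)-q_P(g)}\leq c\,\nu^{-1/3}\norm{g}_*^2\qquad(g\in C_c^\infty),$$
where $c$ depends only on $L$ and a bound for the $C^1$ norms of the $b_l$.
\end{lemma}

\noindent\textbf{Proof:} The pair operator $-2\partial_z^2+V$ has the profile $e^a\asymp1$, so it is critical by (\ref{doob}) and Lemma \ref{crit}. Differentiating $h$ and using (\ref{doob}), we get
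\begin{equation}\label{jastrow}
Q_V(hg)=\int h^2\abs{\grad g}^2-\sum_{(i,j,k)}\int h^2a'(x_{ij})a'(x_{ik})g^2,
\end{equation}
where the sum is over ordered triples of distinct indices. We have
$$h^2=1+2\sum_{p<q}a(x_{pq})+O(\nu^{-4/3}),\qquad a'(z)=-\nu^{1/3}\sum_ll\,b_l(z)\sin(l\nu z)+O(\nu^{-2/3}).$$
In particular $h^2=1+O(\nu^{-2/3})$, which takes care of the first integral in (\ref{jastrow}).

The function $h^2a'(x_{ij})a'(x_{ik})$ vanishes unless $I(x^{\set{i,j,k}})=1$. Up to an error $O(\nu^{-1/3})$ on that set, it equals
$$\sum_{l,m}lm\,b_l(x_{ij})b_m(x_{ik})\sin(l\nu x_{ij})\sin(m\nu x_{ik})\Big(\nu^{2/3}+2\sum_{p<q}\sum_nb_n(x_{pq})\cos(n\nu x_{pq})\Big).$$
Expand the trigonometric factors into plane waves. The amplitudes and their gradients are $O(\nu^{2/3})$. So after one integration by parts against $g^2$, each wave of non-zero frequency contributes $O(\nu^{-1/3})\norm{g}_*^2$.

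The linear form $\pm lx_{ij}\pm mx_{ik}$ is never zero. The form $\pm lx_{ij}\pm mx_{ik}\pm nx_{pq}$ can be zero only if $\set{p,q}=\set{j,k}$ and $l=m=n$. Since the mean of $\sin\alpha\sin\beta\cos(\alpha-\beta)$ is $\frac14$, the terms of frequency zero add up to
$$\frac12\sum_ll^2\,b_l(x_{ij})b_l(x_{ik})b_l(x_{jk}).$$
Each triple occurs six times in (\ref{jastrow}), which gives (\ref{cubes}).\qed

\begin{theorem}\label{paironly}
There is an even $V\in C_c^\infty(\Real)$ such that identical particles on a line, interacting only through the pair potentials $V(x_i-x_j)$, have the following properties. The operators for two, three and four particles are nonnegative. The operator for five particles has infinitely many negative eigenvalues, and $E_n/E_{n+1}\to e^{2\pi/\sigma_0}$.
\end{theorem}

\noindent\textbf{Proof:} By Theorem \ref{main}, it suffices to find $V$ for which the pair and the quadruple are critical and the triple is nonnegative. Call a form coercive if it is at least $c\norm{g}_*^2$ for some $c>0$.

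\medskip

\noindent\textit{Step 1: two three-body potentials.} Let $\chi\geq0$ be continuous, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. On the three-particle plane put
$$P_0=\chi(\abs{x}/t),\qquad P_1=\Big(\abs{x}^2-\frac32\Big)\chi(\abs{x}/t).$$
In the plane $\Delta+\abs{x}^2\geq2$. Apply (\ref{ims}) with two radial cutoffs that vary only on $t/2<\abs{x}<t$. This gives $\Delta+P_1\geq\frac14\one_{\set{\abs{x}<t}}$ for large $t$.

For four particles we have $\sum_T\abs{x^T}^2=\frac83\abs{x}^2$. The bottom of the spectrum of $\Delta+\frac83\abs{x}^2-6$ on $\Real^3$ is $\sqrt{24}-6<0$. So for large $t$ the form $q_{P_1}$ with $N=4$ takes a negative value.

Fix such a $t$ and let $d=4t$. Using $P_1\geq-\frac32\one_{\set{\abs{x}<t}}$ and the Poincar\'e inequality on a disc, we obtain:

\noindent(a) for $N=3$, the forms $q_{P_0}$ and $q_{P_1}$ are coercive;

\noindent(b) for $N=4$, the form $q_{P_0}$ is coercive and $q_{P_1}$ takes a negative value.

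These properties survive a change of $P_0$ and $P_1$ that is bounded by a small multiple of $I$. Since $\abs{x}^2=\frac13(x_{12}^2+x_{13}^2+x_{23}^2)$, each $P_i$ is obtained by evaluating at $(x_{12},x_{13},x_{23})$ a continuous radial function with compact support in $(-d,d)^3$. That function is a uniform limit of sums of products $f_1(z_1)f_2(z_2)f_3(z_3)$ with even $f_j\in C_c^\infty(-d,d)$. By symmetrization and polarization we may take $f_1=f_2=f_3$ in each term, since real coefficients can be absorbed into a cube. So we may assume that $P_0$ and $P_1$ have the form (\ref{cubes}), with disjoint sets of indices $l$, and that (a) and (b) still hold.

By (a), there is $c\in(0,1)$ such that $\Delta+(P_i-cI)/(1-c)\geq0$ on the plane for $i=0,1$. Apply Corollary \ref{four} to these three-body potentials, with zero pair potentials. We obtain a ball $B$ and a constant $c'$ such that

\noindent(c) for $N=4$ and $i=0,1$, we have $q_{P_i}(g)\geq c\norm{g}_*^2-c'\int_Bg^2$.

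\medskip

\noindent\textit{Step 2: a path of pair potentials.} For $0\leq\tau\leq1$ let $P_\tau=(1-\tau)P_0+\tau P_1$. It has the form (\ref{cubes}), with the two groups of functions $b_l$ multiplied by $(1-\tau)^{1/3}$ and $\tau^{1/3}$. Properties (a) and (c) hold for $P_\tau$, uniformly in $\tau$. Let $V_\tau$ and $h_\tau$ be given by Lemma \ref{gadget}, and put $q_\tau(g)=Q_{V_\tau}(h_\tau g)$. Fix $\nu$ so large that (a), (b) and (c) hold for the forms $q_\tau$, with smaller coercivity constants. Then for every $\tau$ the pair is critical and the triple is nonnegative.

For $N=4$ let $\beta(\tau)=\inf_gq_\tau(g)/\norm{g}_*^2$. By (\ref{jastrow}), $\beta$ is continuous. By (b), $\beta(0)>0>\beta(1)$. Choose $\tau$ with $\beta(\tau)=0$, so that the four-particle operator is nonnegative. If it were subcritical, Lemma \ref{crit} would give $\int_Bg^2\preceq q_\tau(g)$, and then (c) would give $\beta(\tau)>0$. Hence it is critical, and $V=V_\tau$ has the required properties.\qed

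\medskip

\noindent\textbf{Remark:} It follows that Theorem \ref{bbv} becomes false if its hypothesis on the subsystems is weakened to nonnegativity.

\subsection{More Examples}

\begin{example} Tuning the Four-Body Force\end{example}

Take identical particles with any critical pair potential and any three-body potential for which the triple is nonnegative, subject to (\ref{decay}). Add the four-body potential $t\one_B$, where $B$ is a large ball centered at $0$. By Corollary \ref{four}, the quadruple is nonnegative for large $t$. There is a least such $t$, and by Lemma \ref{crit} the quadruple is critical at that value. So every such system can be brought under Theorem \ref{main}(ii) by adjusting one parameter.

\begin{example} Two Identical Fermions\end{example}

Consider an admissible system in which particles $4$ and $5$ are identical fermions of mass $m$, and let $m'=m_1+m_2+m_3$. Suppose that the critical quadruples are $\set{1,2,3,4}$ and $\set{1,2,3,5}$. By (\ref{angles}), their angle $\gamma$ satisfies $\sin\gamma=m/(m+m')$. In the sector of functions antisymmetric in $x_4$ and $x_5$, the two entries of $q$ are opposite. Then (\ref{even}) has no root $\sigma\geq0$, and (\ref{odd}) reads
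$$\cosh\frac{\pi\sigma}2=\frac{\sinh\gamma\sigma}{\sigma\cos\gamma}.$$
This equation has a positive root if $\gamma>\cos\gamma$, and no root $\sigma\geq0$ if $\gamma<\cos\gamma$. The equality $\gamma=\cos\gamma$ corresponds to a mass ratio $m/m'\approx2.064$. By Proposition \ref{shells}, there are infinitely many fermionic bound states above this ratio and finitely many below it.

\end{document}
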